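\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A Thouless inequality and the localization--superfluidity dichotomy
for interacting bosons in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\bf Abstract.} We study the ground state of the Bose-Hubbard chain in an arbitrary
bounded ergodic potential, at any strength of the repulsion. We bound the inverse
localization length from below by thermodynamic quantities. For hard-core bosons the
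bound reproduces the Thouless formula. It implies that for almost every chemical
potential there are only two possibilities. Either correlations decay exponentially and
the superfluid stiffness vanishes, or the Luttinger parameter is at least one and the
end-to-end susceptibility decays no faster than a power. The constant one is optimal.
\end{abstract}

\section{Introduction}

The ground state of repulsive bosons in a one-dimensional random potential is expected
to be either a superfluid with algebraically decaying correlations, or an insulator with
exponential decay and zero stiffness \cite{GS,FWGF}. No third phase is expected. The
Luttinger parameter $K$, a dimensionless combination of stiffness and compressibility
\cite{Hal}, should jump to zero at the transition. The predicted jump is $3/2$ for weak
independent disorder \cite{GS}, and it may be larger when weak links dominate
\cite{AKPR}. For a single particle there is a rigorous theory of this kind, valid for all
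ergodic potentials. The Thouless formula \cite{HJ,Th} expresses the inverse localization
length through the density of states, and the results of Kotani \cite{Ko} and of Deift
and Simon \cite{DS} describe the energies at which it vanishes.

Published rigorous work on the interacting problem concerns special regimes. For
impenetrable bosons, Seiringer and Warzel \cite{SW} derived exponential decay of
correlations and absence of superfluidity from one-particle localization; for the lattice
analogue see \cite{KP,SiW}. These results rest on the mapping to free fermions. Others
treat scaling limits and condensation in random media \cite{SYZ,KMSY,BKPS}, weakly
interacting quasi-periodic fermions \cite{Ma}, or spin chains at finite energy \cite{EK}.
In this paper we prove a many-body counterpart of the Thouless formula, and deduce from it
both the absence of a third phase and the jump of $K$. No parameter is assumed to be small
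or large, and there is no localization hypothesis. \\

Let $(V_x)_{x\in\Z}$ be a stationary ergodic sequence with $|V_x|\le v$, and let
$U\in(0,\infty]$. On a finite interval $B\subset\Z$ we consider
\begin{equation}
H_B=-\sum_{x,x+1\in B}\big(a^\dagger_{x+1}a_x+a^\dagger_xa_{x+1}\big)
+\sum_{x\in B}\Big(V_xn_x+\frac U2\,n_x(n_x-1)\Big)
\end{equation}
on the bosonic Fock space. For $U=\infty$ all operators are restricted to $n_x\le1$,
which gives the lattice Tonks-Girardeau gas. We write $(a,b)=\{a+1,\dots,b-1\}$.

The energy $\cE_B(\mu)=\inf\operatorname{spec}(H_B-\mu N)$ is concave and piecewise
linear, so $-\cE_B''=\sum_i\delta_{\mu_i}$. We call the $\mu_i$, counted with
multiplicity, the \emph{addition energies}. If $\mu$ is not one of them, then
$\hat H_B:=H_B-\mu N-\cE_B(\mu)$ has a unique ground state, with some particle number
$N_B$. For almost every $\mu$ this is almost surely the case for all chains and rings
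that appear below, and we assume it throughout.

Our results relate the following quantities.
\begin{enumerate}
\item The {\bf end-to-end susceptibility}. With $\langle\,\cdot\,\rangle$ the ground state
expectation, let
\begin{equation}
\chi_B(x,y):=\langle a_y\hat H_B^{-1}a_x^\dagger\rangle
+\langle a_x^\dagger\hat H_B^{-1}a_y\rangle\,,\qquad
T(a,b):=\chi_{(a,b)}(a+1,b-1)\,,
\end{equation}
and $T(a,a+1):=1$. The kernel $\chi_B$ is positive and symmetric. For $U=\infty$, $T$ is
the modulus of the one-particle Green function between the two ends of the chain.

\item The {\bf compressibility} and the {\bf superfluid stiffness}. Close
$\Lambda_L=\Z\cap[-L/2,L/2)$ to a ring, and let $H_L(g)$ be the Hamiltonian with hopping
terms $e^{g}a^\dagger_{x+1}a_x+e^{-g}a^\dagger_xa_{x+1}$. The choice $g=i\theta/L$ twists
the boundary condition by the phase $\theta$. Real $g$ is an imaginary vector potential,
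as in \cite{NV,HN,LN}. Let $E_L(N,g)$ be the $N$-particle eigenvalue with smallest real
part. For real $g$ it is real, by the Perron-Frobenius theorem, and we set
\begin{equation}
\cE_L(\mu,g):=\min_N\big(E_L(N,g)-\mu N\big)\,,\qquad
p(\mu,g):=\limsup_{L\to\infty}\frac{-\E\,[\cE_L(\mu,g)]}{L}\,.
\end{equation}
The pressure $p(\mu):=p(\mu,0)$ is convex. Its derivative is the density $\rho$, and the
compressibility $\kappa=\rho'$ exists almost everywhere. The stiffness and the Luttinger
parameter are
\begin{equation}\label{def:rhos}
\rho_s(\mu):=\limsup_{g\to0}\frac{p(\mu,g)-p(\mu)}{g^2}\,,\qquad
K:=\pi\sqrt{2\kappa\rho_s}\,.
\end{equation}
This normalization corresponds to an energy shift $\theta^2\rho_s/L$ under a twist, as in
\cite{SW}.
\end{enumerate}

\section{Results}

\subsection{The Lyapunov exponent and first consequences}

We define the many-body Lyapunov exponent, or inverse localization length, by
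\begin{equation}
\lambda(\mu):=\limsup_{L\to\infty}\frac{-\E\,[\log T(0,L)]}{L}\,.
\end{equation}
Its positivity implies localization in all the usual static senses. Let
$\gamma_L(x,y)=\langle a_x^\dagger a_y\rangle$ be the one-particle density matrix of the
ground state of $H_L(0)-\mu N$, and let $N_\mu$ be the particle number of that state.

\begin{proposition}\label{prop:loc}
For almost every $\mu$ one has $\lambda(\mu)\ge0$ and
\begin{equation}\label{eq:lower}
\E\,[\log T(0,L)]\ge-\lambda(\mu)L-C(\mu)\log L\qquad\text{for all }L\ge2\,.
\end{equation}
If $0<\lambda'<\lambda(\mu)$, then:
\begin{enumerate}
\item almost surely there is an $A<\infty$ such that
$\gamma_L(0,y)\le Ae^{-\lambda'|y|}$ for all $L$ and all $y\in\Lambda_L$, and
$\|\gamma_L\|/L\to0$;
\item there is a $c>0$ such that almost surely, for all large $L$ and all real $\theta$,
\[
0\le E_L(N_\mu,i\theta/L)-E_L(N_\mu,0)\le\theta^2e^{-cL}\,;
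\]
\item $p(\mu,g)=p(\mu)$ for $|g|\le\lambda'$. In particular, $\rho_s(\mu)=0$.
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:loc}. Parts 1 and 2 are the ground state versions,
for general $U$, of the conclusions of \cite{SW}.

\subsection{The Thouless inequality}

The energy per site needed to drive a current $j>0$ is the Legendre transform
\begin{equation}
\sigma(\mu,j):=\sup_{g\ge0}\big[\,jg-p(\mu,g)+p(\mu)\,\big]\ge0\,.
\end{equation}

\begin{theorem}\label{thm:thouless}
For every $j>0$ and almost every $\mu$,
\begin{equation}\label{eq:thouless}
\lambda(\mu)\ \ge\ \int\log\tanh\frac{|\mu-\mu'|}{2j}\,d\rho(\mu')
+\int\frac{\sigma(\mu',j)}{4j^2\cosh^2\frac{\mu-\mu'}{2j}}\,d\mu'\,.
\end{equation}
\end{theorem}

The right side involves only ground state energies per unit length. For $U=\infty$ the
measure $d\rho$ is the density of states of the one-particle operator
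$\psi_x\mapsto-\psi_{x+1}-\psi_{x-1}+V_x\psi_x$. In the limit $j\to\infty$,
\eqref{eq:thouless} then gives the lower bound
\begin{equation}\label{eq:classical}
\lambda_0(\mu):=\int\log|\mu-\mu'|\,d\rho_{U=\infty}(\mu')\,,
\end{equation}
which by the Thouless formula \cite{PF} is exactly the one-particle Lyapunov exponent.
Energies depend continuously on $U$, and so we obtain the following.

\begin{corollary}\label{cor:largeU}
For every bounded interval $I$ and every $\varepsilon>0$, the Lebesgue measure of
$\{\mu\in I:\lambda(\mu)<\lambda_0(\mu)-\varepsilon\}$ tends to zero as $U\to\infty$.
\end{corollary}

Thus localization of the Tonks-Girardeau gas survives at large finite $U$, with almost the
same rate and for most $\mu$, whenever $\lambda_0>0$. This covers Bernoulli and
quasi-periodic potentials, with no regularity or Diophantine condition.
Theorem~\ref{thm:thouless} is proved in Section~\ref{sec:thouless}, and the corollary in
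Appendix~\ref{app}.

\subsection{The dichotomy and the jump of the Luttinger parameter}

The opposite limit $j\to0$ leads to our main result.

\begin{theorem}\label{thm:main}
For every $U\in(0,\infty]$, every bounded ergodic potential and almost every $\mu$,
\begin{equation}\label{eq:gc}
\lambda(\mu)=\sup\{g\ge0:\ p(\mu,g)=p(\mu)\}\,,
\end{equation}
and exactly one of the following alternatives holds.
\begin{description}
\item[Insulator:] $\lambda(\mu)>0$. Then $\rho_s=K=0$, and all conclusions of
Proposition~\ref{prop:loc} hold.
\item[Superfluid:] $\lambda(\mu)=0$. Then $K\ge1$, and
$\E\,[\log T(0,L)]\ge-C\log L$ for all $L\ge2$.
\end{description}
\end{theorem}

In particular, vanishing stiffness forces exponential localization, and $K$ takes no value
in $(0,1)$. The constant is optimal. For $V=0$, $U=\infty$ and $|\mu|<2$ one has
$\rho_s=\pi^{-1}\sin\pi\rho$ and $\kappa=(2\pi\sin\pi\rho)^{-1}$, so $K=1$. This value is
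the analogue of the Monge-Amp\`ere identity for planar dimers \cite{KOS}. Formula
\eqref{eq:gc} identifies the inverse localization length with the critical imaginary
field. For a single particle this is due to Hatano and Nelson \cite{HN} and to Goldsheid
and Khoruzhenko \cite{GK}.

Since $\rho_s\le\rho$, the equation of state alone gives a criterion for localization. It
is a many-body version of the Deift-Simon inequality \cite{DS}.

\begin{corollary}\label{cor:ds}
Almost every $\mu$ with $2\pi^2\rho\kappa<1$ is insulating. For every $\mu_0$, the
superfluid values $\mu<\mu_0$ form a set of measure at most $\pi^2\rho(\mu_0)^2$.
\end{corollary}

Both statements are proved in Section~\ref{sec:main}. We point out what is not proved
here. We do not obtain the larger constant $3/2$ predicted for independent potentials, and
we do not treat the continuum gas. The lower bound on $K$ refers to the stiffness
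\eqref{def:rhos}. On a finite ring, real and imaginary twists have the same second-order
response, but we do not show that they agree in the superfluid when $L\to\infty$ is taken
first. In the insulator both responses vanish.

\section{Proof of the Thouless inequality}\label{sec:thouless}

The idea is to consider the amplitude for sending $q$ particles through the chain, at
regular time intervals and with a delay of $n$ intervals. For free fermions it is a
Toeplitz determinant, and it solves the discrete Hirota equation in $(q,n)$. We show that
for interacting bosons it is a subsolution. A maximum principle then bounds the case
$q=1$ by the behavior at infinity, which is determined by energies.

Constants $C,c$ may depend on $U$, $v$, $\mu$ and on the auxiliary parameters in use. They
do not depend on $L$ unless we say so.

\subsection{Elementary bounds}

Let $U<\infty$. In any ground state of a chain or an untwisted ring,
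\[
0\le\langle a_x^\dagger[H-\mu N,a_x]\rangle
=\sum_{y\sim x}\langle a_x^\dagger a_y\rangle+(\mu-V_x)\langle n_x\rangle
-U\langle n_x(n_x-1)\rangle\,.
\]
Evaluating this at a site where $\langle n_x\rangle$ is largest gives
\begin{equation}\label{eq:nbar}
\langle n_x\rangle\le\bar n:=1+(2+v+|\mu|)/U\qquad\text{for all }x\,,
\end{equation}
which is trivially true for $U=\infty$. Hence deleting a bond changes the ground state
energy by at most $2\bar n$. It follows that $-\E[\cE_B(\mu)]/|B|=p(\mu)+O(\bar n/|B|)$,
and likewise for rings. Also, at most $\bar n|B|$ addition energies lie below $\mu$.

The trace of $e^{-\beta H_L(g)}$ in each sector is even in $g$ and is the Laplace
transform of a positive measure. So $p(\mu,g)$ is even and convex in $g$. The Hermitian
part of $H_L(g)$ is the Hamiltonian with hopping amplitude $\cosh g$. Denoting its
pressure by $p^g$, we have
\begin{equation}\label{eq:herm}
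p(\mu)\le p(\mu,g)\le p^g(\mu)\le p(\mu+2\cosh g-2)\,.
\end{equation}
The same inequalities hold in finite volume. In particular,
$0\le-\cE_L(\mu,g)/L\le C(1+|\mu|+e^{|g|})^2$, with $C$ depending only on $v$ and
$\min\{U,1\}$.

\subsection{Two correlation inequalities}

In this subsection $B$ is a chain or a ring with amplitudes $J_{yx}\ge0$ for hopping from
$x$ to $y$, at inverse temperature $\beta<\infty$. A \emph{source} is an operator
$a_x^\dagger(\tau)$ at imaginary time $\tau$. A \emph{sink} is an operator $a_x(\tau)$, or
its integral over a time interval. For a collection $X$ of sources and sinks,
$\langle X\rangle$ is the time-ordered Gibbs expectation of their product, with normal
ordering at equal times. We write
$G_B(x,y;\tau)=\langle a_x^\dagger(0)\,a_y(\tau)\rangle$.

\begin{lemma}\label{lem:corr}
For any collection $X$, sources $s,s'$ and sinks $t,t'$,
\begin{equation}\label{eq:kuo}
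\big|\langle X\rangle\langle Xsts't'\rangle-\langle Xst\rangle\langle Xs't'\rangle\big|
\le\langle Xst'\rangle\langle Xs't\rangle\,.
\end{equation}
For $x\in\Lambda\subset B$, and with $G_\Lambda(x,y;\tau):=0$ if $y\notin\Lambda$,
\begin{equation}\label{eq:sl}
G_B(x,y;\tau)\le G_\Lambda(x,y;\tau)+\sum_{u\in\Lambda,\,u'\in B\setminus\Lambda}J_{u'u}
\int_0^\beta G_\Lambda(x,u;\tau')\,G_B(u',y;\tau-\tau')\,d\tau'\,.
\end{equation}
\end{lemma}

The first bound is a non-planar form of Kuo's condensation identity \cite{Kuo}. The second
is an inequality of Simon-Lieb type \cite{Si,Li}. The proof uses the exchange of
alternating paths from dimer theory \cite{HL,Kuo}. A representation of the $XY$ model by
perfect matchings was given by Bravyi and Gosset \cite{BG}.

\begin{proof}
We first construct a weighted bipartite graph. Take a small $\delta>0$ and an integer $m$,
with $\delta=1/(Um)$ if $U<\infty$ and $m=1$ if $U=\infty$. Let
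$P_{xx}=1+\delta(\mu-V_x)$, and $P_{yx}=\delta J_{yx}$ for $y\ne x$. A \emph{channel} is a
triple $(x,l,i)$, where $x\in B$, $1\le l\le m$, and $i$ is a time slice modulo
$\lfloor\beta/\delta\rfloor$. Each channel has one white and one black vertex, joined by
an edge of weight $1$. The black vertex of $(x,l,i)$ is joined to the white vertex of
$(y,l',i+1)$ with weight $P_{yx}/m$.

A source at $(x,\tau)$ is an extra black vertex, joined with weight $m^{-1/2}$ to the
white vertices of the channels $(x,\cdot,\lfloor\tau/\delta\rfloor+1)$. A sink is an extra
white vertex, joined in the same way to the black vertices of
$(x,\cdot,\lfloor\tau/\delta\rfloor)$. An integrated sink is a single vertex, joined to
all slices in its time interval with weight $\delta m^{-1/2}$. Let $\mathcal Z_B(X)$ be
the weighted sum over perfect matchings of the graph with the extra vertices $X$.

Call a channel occupied if its two vertices are not matched to each other. Given the
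occupied channels in two consecutive slices, the sum over matchings between them is a
permanent. This permanent is a matrix element of the second quantization
$\Gamma(\iota P\iota^*)$, where $\iota e_x=m^{-1/2}\sum_le_{x,l}$. Let $Q$ project onto at
most one particle per channel. Then
\[
W:=\Gamma(\iota^*)\,Q\,\Gamma(\iota)=\prod_x\prod_{0\le i<n_x}(1-i/m)\,,\qquad
\mathcal Z_B(\emptyset)=\tr\,(W\Gamma(P))^{\lfloor\beta/\delta\rfloor}\,.
\]
Each extra vertex inserts the corresponding $a^\dagger$ or $a$ into this trace. In every
sector, $W\Gamma(P)=1-\delta(H-\mu N)+O(\delta^2)$; for $U=\infty$ this holds after
compression to the range of $W$. For $U<\infty$ the sum over sectors is dominated, since
$\|\Gamma(P)\|\le e^{C\delta N}$ and $\|W\|\le e^{-\delta U(N^2/|B|-N)/2}$ in the
$N$-particle sector. Therefore
$\mathcal Z_B(X)/\mathcal Z_B(\emptyset)\to\langle X\rangle$ as $\delta\to0$.

Now superpose a matching counted by $\mathcal Z_B(Xst)$ and one counted by
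$\mathcal Z_B(Xs't')$. The alternating path starting at $s$ ends at $t$ or at $s'$, by
bipartiteness. Exchanging the two matchings along this path preserves the product of the
weights and is injective. The result is a pair counted by
$\mathcal Z_B(X)\mathcal Z_B(Xsts't')$ in the first case, and by
$\mathcal Z_B(Xs't)\mathcal Z_B(Xst')$ in the second. This gives one half of
\eqref{eq:kuo}. For the other half, start from a pair counted by
$\mathcal Z_B(Xsts't')\mathcal Z_B(X)$. The path from $s$ then ends at $t$ or at $t'$.

For \eqref{eq:sl}, let $s=a_x^\dagger(0)$ and $t=a_y(\tau)$, and superpose matchings
counted by $\mathcal Z_B(st)$ and $\mathcal Z_\Lambda(\emptyset)$. If the path from $s$
reaches $t$ without leaving $\Lambda$, the exchange gives a pair counted by
$\mathcal Z_B(\emptyset)\mathcal Z_\Lambda(st)$. Otherwise the path first leaves $\Lambda$
along an edge of the first matching. This edge runs from a black vertex $(u,l,i)$ to a
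white vertex $(u',l',i+1)$ and has weight $\delta J_{u'u}/m$. Delete it, and exchange the
matchings along the preceding part of the path. For a given edge this is again injective.
We obtain a matching on $\Lambda$ which covers $s$ and misses the black vertex $(u,l,i)$,
and a matching on $B$ which covers $t$ and misses the white vertex $(u',l',i+1)$. Summing
over $l$ and $l'$, with a factor $m^{-1/2}$ each, turns the missing vertices into a sink
at $u$ and a source at $u'$. The sum over $i$ converges to the integral in \eqref{eq:sl}.
\end{proof}

When the ground state is unique, \eqref{eq:kuo} passes to the limit $\beta\to\infty$, and
$\int_0^\beta G_B(x,y;\tau)\,d\tau\to\chi_B(x,y)$.

\subsection{A bound in finite volume}

Fix $h>0$ and $B=(0,L)$ with $L\ge3$. The operator
\begin{equation}
S:=a_1^\dagger\int_0^he^{-(h-\tau)\hat H_B}\,a_{L-1}\,e^{-\tau\hat H_B}\,d\tau
\end{equation}
removes a particle at the right end and then inserts one at the left end. Let $r_n$ be its
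spectral radius in the sector with $N_B+n$ particles, with $r_n=0$ if there is no such
sector. Set
\[
\Pi(\nu):=\sup_{n\in\Z}\,(\log r_n+\nu n)\,,\qquad k(\nu):=\frac1{4\cosh^2(\nu/2)}\,.
\]
The function $k$ is an even probability density, and
\begin{equation}\label{eq:logistic}
\int(\nu+b)_+\,k(\nu)\,d\nu=\log(1+e^b)\,.
\end{equation}

\begin{proposition}\label{prop:finite}
With $\mu_i$ the addition energies of $B$,
\begin{equation}\label{eq:finite}
\log T(0,L)\le\int\Pi(\nu)k(\nu)\,d\nu-\sum_i\log\big(1-e^{-h|\mu_i-\mu|}\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
In this proof constants may depend on $B$.

\emph{Step 1: a subsolution.} Let $s_i=a_1^\dagger(ih)$ and
$t_i=\int_{(i-1)h}^{ih}a_{L-1}(\tau)\,d\tau$. For $q\ge1$ and $n\in\Z$ define the ground
state amplitudes
\[
Z_q(n):=\langle s_1\cdots s_q\,t_{n+1}\cdots t_{n+q}\rangle\,,\qquad Z_0(n):=1\,.
\]
Then $\sum_nZ_1(n)=T(0,L)$. Apply \eqref{eq:kuo} with
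$X=\{s_2,\dots,s_q,t_{n+2},\dots,t_{n+q}\}$ and
$(s,t,s',t')=(s_1,t_{n+1},s_{q+1},t_{n+q+1})$. By invariance under time translations,
\begin{equation}\label{eq:hirota}
Z_q(n)^2\le Z_{q+1}(n)Z_{q-1}(n)+Z_q(n+1)Z_q(n-1)\,.
\end{equation}

\emph{Step 2: an exact solution.} List the addition energies above and below $\mu$ as
$\mu_1^\pm,\mu_2^\pm,\dots$, in order of increasing distance from $\mu$. Put
$\alpha_i^\pm=e^{-h|\mu_i^\pm-\mu|}$, with $\alpha_i^\pm=0$ once the list is exhausted.
In the sector with $N_B\pm q$ particles, the inequality
$H_B-\mu_q^\pm N\ge\cE_B(\mu_q^\pm)$ gives $\hat H_B\ge\sum_{i\le q}|\mu_i^\pm-\mu|$. Thus
\begin{equation}\label{eq:alpha}
\|e^{-h\hat H_B}\|\le\alpha_1^\pm\cdots\alpha_q^\pm\qquad\text{in that sector.}
\end{equation}
Replace $r_0$ by $\max\{r_0,\varepsilon\}$, and let $\omega_n$ be the least concave
majorant of $\log r_n$. Put $c_0=e^{\omega_0}$ and
$\xi_i^\pm=e^{\omega_{\pm i}-\omega_{\pm(i-1)}}$, with $\xi_i^\pm=0$ if
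$\omega_{\pm i}=-\infty$. The energy grows quadratically with the particle number, so
$\log r_n\le C-cn^2$, and the sequences $\alpha^\pm$ and $\xi^\pm$ are summable. By
construction,
\begin{equation}\label{eq:xi}
r_{\pm n}\le c_0\,\xi_1^\pm\cdots\xi_n^\pm\,,\qquad
\max\{\Pi(\nu),\log\varepsilon\}=\log c_0+\sum_{\pm,\,i}(\pm\nu+\log\xi_i^\pm)_+\,.
\end{equation}

Now increase $c_0$ by $\eta$, and increase each $\alpha_i^\pm$ and $\xi_i^\pm$ by
$\eta/i^2$. Here $\eta>0$ is so small that $\alpha_1^\pm<1$ still holds. We keep the same
symbols, so that the inequalities in \eqref{eq:alpha} and \eqref{eq:xi} are now strict.
Define
\[
\Phi(z)=\sum_{n\in\Z}\varphi_nz^n:=c_0\prod_{i\ge1}
\frac{(1+\xi_i^+z)(1+\xi_i^-/z)}{(1-\alpha_i^+z)(1-\alpha_i^-/z)}\,,\qquad
D_q(n):=\det(\varphi_{n+l-i})_{i,l=1}^q\,,
\]
for $|z|=1$, and $D_0(n):=1$. By the Desnanot-Jacobi identity, $D$ satisfies
\eqref{eq:hirota} with equality.

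The Toeplitz matrix of each factor of $\Phi$ has non-negative minors \cite{AESW}. By the
Cauchy-Binet formula, $D_q(\pm n)$ is therefore at least any single product of minors of
the factors that leads from $\{1,\dots,q\}$ to $\{1\pm n,\dots,q\pm n\}$. One choice lets
the factor containing $\alpha_i^\pm$ move the $i$th leading index by $n$ steps, for
$i=1,\dots,q$. Another lets each factor containing $\xi_1^\pm,\dots,\xi_n^\pm$ move all
indices by one step. The remaining factors contribute principal minors equal to $1$.
Hence, for $n\ge0$,
\begin{equation}\label{eq:Dlower}
D_q(\pm n)\ge c_0^q\max\big\{(\alpha_1^\pm\cdots\alpha_q^\pm)^n,\
(\xi_1^\pm\cdots\xi_n^\pm)^q\big\}>0\,.
\end{equation}

\emph{Step 3: comparison at infinity.} We claim that $R_q(n):=Z_q(n)/D_q(n)\le1$ for all
but finitely many pairs $(q,n)$. There are three regimes.

If $q$ is fixed and $n\to\pm\infty$, the system evolves with $N_B\pm q$ particles during
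all but a bounded number of the $|n|$ periods. By \eqref{eq:alpha} and \eqref{eq:Dlower},
$R_q(n)\to0$.

If $n$ is fixed and $q\to\infty$, then $Z_q(n)$ is a fixed matrix element of $S^{q-|n|}$
in the sector with $N_B+n$ particles. By \eqref{eq:xi} and \eqref{eq:Dlower},
$R_q(n)\to0$.

Finally, let $m=\min\{q,|n|\}$ be large, and put $m'=\max\{q,|n|\}$. If $n<0$ then
$Z_q(n)=0$, because there are too few particles to remove. If $n>0$, the particle number
never exceeds $N_B+m$, and it is at least $N_B+m/2$ during at least $m'-2$ full periods.
Hence
\[
Z_q(n)\le\big(h(N_B+m+1)\big)^q\,e^{-cm^2(m'-2)}\,,\qquad\text{whereas}\qquad
D_q(n)\ge c_0^q\,(\eta/m^2)^{mm'}\,.
\]
So $R_q(n)\le1$ once $m$ exceeds some $m_0$. The first two regimes cover $m\le m_0$, and
the claim follows.

\emph{Step 4: the maximum principle.} Suppose that $R^*:=\sup R>1$. The supremum is
attained at finitely many points, all with $q\ge1$. Choose one with $q$ maximal. Then
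$R_{q+1}(n)<R^*$, and \eqref{eq:hirota} gives
\[
(R^*)^2D_q(n)^2<(R^*)^2\big[D_{q+1}(n)D_{q-1}(n)+D_q(n+1)D_q(n-1)\big]
=(R^*)^2D_q(n)^2\,,
\]
a contradiction. Thus $Z_1(n)\le\varphi_n$ for all $n$, and $T(0,L)\le\Phi(1)$. Let
$\eta\to0$. By \eqref{eq:logistic} and \eqref{eq:xi},
\[
\log c_0+\sum_{\pm,\,i}\log(1+\xi_i^\pm)
=\int\max\{\Pi(\nu),\log\varepsilon\}\,k(\nu)\,d\nu\,.
\]
Letting $\varepsilon\to0$ gives \eqref{eq:finite}.
\end{proof}

Next we compare $S$ with the evolution on the ring $\{0,\dots,L-1\}$. The additional site
$0$ stores the particle between its removal and its reinsertion.

\begin{lemma}\label{lem:ring}
For every $g\ge0$ and every real $\nu$, with $C$ independent of $\nu$,
\begin{equation}\label{eq:ring}
\Pi(\nu)\le h\Big[\cE_B(\mu)-\cE_L\Big(\mu+\frac\nu h+\frac2{hL},\,g\Big)\Big]
-gL-\nu N_B+2\log L+C\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix the particle number $N$. Conjugating $H_L(g)$ with $\exp(g\sum_xxn_x)$ gives an
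operator $H$ in which hopping from $L-1$ to $0$ has amplitude $e^{gL}$, the reverse hop
has amplitude $e^{-gL}$, and all other amplitudes are $1$. Let $H'$ be $H$ without the two
bonds at site $0$, and let $\varepsilon=(1+N)^{-2}$. In the occupation number basis the
off-diagonal entries of $-H$ are non-negative, and the diagonal entries of $H$ are at most
$C/\varepsilon$. Keeping a single term of the Dyson series, we get the entrywise bounds
\[
e^{-hH}\ge e^{gL}\int_0^he^{-(h-\tau)H'}a_0^\dagger a_{L-1}e^{-\tau H'}d\tau\,,\qquad
e^{-\varepsilon H}\ge c\,\varepsilon\,a_1^\dagger a_0\,.
\]
Multiply these and compress to the configurations with $n_0=0$. This gives, entrywise,
\[
S\le C\varepsilon^{-1}e^{-gL}\,e^{h(\cE_B(\mu)+\mu N)}\,
\big[e^{-(h+\varepsilon)H}\big]_{n_0=0}\,.
\]
The spectral radius is monotone in the entries, and $-\varepsilon E_L(N,g)\le C$.
Therefore
\[
\log r_{N-N_B}\le h\big[\cE_B(\mu)+\mu N-E_L(N,g)\big]-gL+2\log(1+N)+C\,.
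\]
Use $\log(1+N)\le\log L+N/L$, add $\nu(N-N_B)$, and maximize over $N$.
\end{proof}

\subsection{The thermodynamic limit}

\begin{proof}[Proof of Theorem~\ref{thm:thouless}]
Let $h=1/j$. Let $g(\nu)\ge0$ be a measurable function with finitely many values, and
insert \eqref{eq:ring} with $g=g(\nu)$ into \eqref{eq:finite}. The term $\nu N_B$
integrates to zero. Take expectations and divide by $L$. By Fatou's lemma and the bound
after \eqref{eq:herm}, the $\limsup$ of the first term of \eqref{eq:finite} is at most
\[
\int\big[hp(\mu+\nu/h,g(\nu))-hp(\mu)-g(\nu)\big]k(\nu)\,d\nu\,.
\]
The second term becomes $W_L(\mu):=-\int\log(1-e^{-h|\mu-\mu'|})\,d\rho_L(\mu')$, where
$d\rho_L=L^{-1}\E[\sum_i\delta_{\mu_i}]$. Convergence of the convex functions
$-\E[\cE_B]/L$ implies that $d\rho_L\to d\rho$ vaguely, and the distribution functions
grow at most linearly, uniformly in $L$. Let $W$ be the corresponding integral with
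$d\rho$. Then $\int_IW_L\to\int_IW$ for every bounded interval $I$. By Fatou's lemma,
$\liminf_LW_L\le W$ almost everywhere. Hence, outside a null set that does not depend on
the function $g$,
\begin{equation}\label{eq:pre}
\lambda(\mu)\ge\int\big[g(\nu)-hp(\mu+\nu/h,g(\nu))+hp(\mu)\big]k(\nu)\,d\nu
+\int\log\big(1-e^{-h|\mu-\mu'|}\big)\,d\rho(\mu')\,.
\end{equation}
Since $p$ is continuous in $g$, monotone convergence allows us to take the supremum over
$g$ under the integral. The square bracket then becomes
$h\sigma(\mu+\nu/h,j)-h[p(\mu+\nu/h)-p(\mu)]$. Finally, by \eqref{eq:logistic} and
$p''=d\rho$,
\[
h\int\big[p(\mu+\nu/h)-p(\mu)\big]k(\nu)\,d\nu
=\int\log\big(1+e^{-h|\mu-\mu'|}\big)\,d\rho(\mu')\,.
\]
Combining the two logarithms gives \eqref{eq:thouless}.
\end{proof}

\section{Proof of the dichotomy}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g_c(\mu)$ be the right side of \eqref{eq:gc}. For integers $m\ge1$ put
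\[
\rho_s^{(m)}(\mu):=\sup_{0<g\le1/m}\frac{p(\mu,g)-p(\mu)}{g^2}\,.
\]
These functions decrease to $\rho_s$. By \eqref{eq:herm} they are non-negative and grow at
most linearly in $\mu$. We fix a $\mu$ at which $\rho$ is differentiable,
Proposition~\ref{prop:loc} applies, and \eqref{eq:thouless} holds for all rational $j$. We
also require $\mu$ to be a Lebesgue point of $\rho_s^{(m)}$ and of $\min\{g_c,m\}$ for
every $m$. Almost every $\mu$ has these properties.

The kernel $-\log\tanh(|\nu|/2)$ is symmetric decreasing and decays exponentially. Its
integral is $4\sum_{n\text{ odd}}n^{-2}=\pi^2/2$. Differentiability of $\rho$ at $\mu$
therefore turns \eqref{eq:thouless} into
\begin{equation}\label{eq:smallj}
\lambda(\mu)\ge\frac1j\int\sigma(\mu+j\nu,j)\,k(\nu)\,d\nu-\frac{\pi^2}2\,\kappa(\mu)\,j
+o(j)\qquad(j\to0)\,.
\end{equation}
By definition, $\sigma(\mu',j)\ge jg_c(\mu')$. So \eqref{eq:smallj} gives
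$\lambda(\mu)\ge g_c(\mu)$. The reverse inequality is part 3 of
Proposition~\ref{prop:loc}. This proves \eqref{eq:gc}.

If $\lambda(\mu)>0$, Proposition~\ref{prop:loc} gives the first alternative. Suppose that
$\lambda(\mu)=0$. For $b>0$ and $j\le1/(bm)$, the choice $g=bj$ shows that
\[
\sigma(\mu',j)\ge j^2\big(b-b^2\rho_s^{(m)}(\mu')\big)\,.
\]
Insert this into \eqref{eq:smallj}, divide by $j$, and let first $j\to0$ and then
$m\to\infty$. We obtain
\[
b-b^2\rho_s(\mu)\le\frac{\pi^2}2\,\kappa(\mu)\qquad\text{for all }b>0\,.
\]
Hence $\rho_s>0$, and $b=1/(2\rho_s)$ gives $2\pi^2\kappa\rho_s\ge1$. The bound on
$\E[\log T]$ is \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ds}]
The last bound in \eqref{eq:herm} gives $\rho_s\le\rho$ wherever $p$ is differentiable.
Thus $\pi^2(\rho^2)'\ge1$ almost everywhere on the superfluid set. Now integrate, using
that $\rho^2$ is non-decreasing and vanishes for $\mu<-2-v$.
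\end{proof}

\section{Proof of decay of correlations}\label{sec:loc}

It remains to prove Proposition~\ref{prop:loc}. An \emph{arc} is a proper connected subset
of the ring $\Lambda_L$, regarded as an open chain. We define $\chi$ and $T$ for arcs as
for intervals. Let $M_B:=2+\max_{x,y}\chi_B(x,y)$, with $M_\emptyset:=2$.

\begin{lemma}\label{lem:wegner}
For almost every $\mu$ one has $\E[\log M_{(0,L)}]\le C\log L$ for all $L\ge2$. Moreover,
almost surely and for all large $L$, the bound $M_B\le L^{10}$ holds for all intervals
$B\subset[-L,L]$ and all arcs $B$ of $\Lambda_L$.
\end{lemma}

\begin{proof}
By \eqref{eq:nbar} and \eqref{eq:alpha},
$\chi_B(x,y)\le(2\bar n+1)/\min_i|\mu-\mu_i|$. A bounded set contains at most $C|B|$
addition energies. So $\int_IM_B^{1/2}\,d\mu\le C|B|$ for every bounded interval $I$. For
each $L$ there are $O(L^2)$ sets $B$ in question. Therefore
$\sum_LL^{-5}\sum_B\E[M_B^{1/2}]<\infty$ for almost every $\mu$. Both claims follow, the
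first by Jensen's inequality.
\end{proof}

Integrate \eqref{eq:sl} over $\tau$ and let $\beta\to\infty$. For $B=(a,b)$ and $m\in B$,
the choices $\Lambda=(m,b)$ and $\Lambda=(a,m)$, with $x$ the end point of $B$ in
$\Lambda$, give
\begin{equation}\label{eq:end}
\chi_B(m,b-1)\le M_B\,T(m,b)\,,\qquad\chi_B(m,a+1)\le M_B\,T(a,m)\,,
\end{equation}
as well as $T(a,b)\le T(a,m)\,\chi_B(m,b-1)$. These bounds are trivial if $\Lambda$ is
empty. Consequently
\begin{equation}\label{eq:sub}
T(a,b)\le T(a,m)\,T(m,b)\,M_{(a,b)}\,.
\end{equation}

Since $T(0,L)\le M_{(0,L)}$, Lemma~\ref{lem:wegner} shows that $\lambda\ge0$. For
$e_L:=\E[\log T(0,L)]$, \eqref{eq:sub} gives $e_{2L}\le2e_L+C\log L$. Iterating, we find
$e_{2^mL}/(2^mL)\le(e_L+C\log L)/L$ for all $m$, with a new constant $C$. This proves
\eqref{eq:lower}. The next lemma is an almost subadditive ergodic theorem in the spirit of
\cite{De}.

\begin{lemma}\label{lem:erg}
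For almost every $\mu$ and every $0<\lambda'<\lambda(\mu)$, almost surely,
\[
\log T(a,b)\le-\lambda'(b-a)+o(L)\qquad\text{uniformly in }-L\le a<b\le L\,.
\]
\end{lemma}

\begin{proof}
Fix $\ell\ge2$ and a shift $z\in\Z$. Call $(z+2^m\ell i,\,z+2^m\ell(i+1))$, $i\in\Z$, a
block of level $m$. The maximal blocks in $(a,b)$, together with at most two pieces
shorter than $\ell$, divide $(a,b)$ into $O(\log L)$ parts. Use \eqref{eq:sub} to separate
these parts, and then to bisect each block down to level $0$. With
Lemma~\ref{lem:wegner},
\[
\log T(a,b)\le\sum_{\text{level }0}\log T+\sum_{\text{level}\,\ge1}\log M+O(\log^2L)\,,
\]
where the sums run over the blocks contained in $(a,b)$. Now average over $z$. A given
interval of length $2^m\ell$ is a block for a fraction $(2^m\ell)^{-1}$ of the shifts.
Hence
\[
\log T(a,b)\le\sum_{x=a}^{b-\ell}Y_x+O(\log^2L)\,,\qquad
Y_x:=\frac{\log T(x,x+\ell)}\ell+\sum_{m\ge1}\frac{\log M_{(x,x+2^m\ell)}}{2^m\ell}\,.
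\]
The sequence $Y_x$ is stationary and ergodic, and its positive part is integrable. Its
mean is at most $(e_\ell+C\log\ell)/\ell$, which is less than $-\lambda'$ for a suitable
$\ell$. Birkhoff's theorem, applied after truncating $Y_x$ from below, completes the
proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}, parts 1--3]
For a Hermitian Hamiltonian, $G(x,y;\tau)^2\le G(x,x;\tau)G(y,y;\tau)$, and $G(x,x;\tau)$
is convex in $\tau\in(0,\beta)$. By \eqref{eq:nbar} it follows that
\begin{equation}\label{eq:supG}
G(x,y;\tau)\le\bar n+2\qquad\text{for all }\tau\text{, once }\beta\text{ is large.}
\end{equation}

\emph{The density matrix.} Apply \eqref{eq:sl} on the ring, with $\tau=0$ and
$\Lambda=(-|y|,|y|)$, and let $\beta\to\infty$. By \eqref{eq:end} and \eqref{eq:supG},
\[
\gamma_L(0,y)\le(\bar n+2)\,M_\Lambda\,\big[T(0,|y|)+T(-|y|,0)\big]\,.
\]
The right side does not depend on $L$. Lemmas~\ref{lem:wegner} and \ref{lem:erg}, with a
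rate slightly larger than $\lambda'$, give the exponential bound. The same argument with
center $x$ gives $\gamma_L(x,y)\le A_xe^{-\lambda'r}$, where
$r=\min\{|x-y|,\dist(x,\Lambda_L^c)\}$ and $A_x$ is stationary and finite. Since also
$\gamma_L(x,y)\le\bar n$, the ergodic theorem yields $\tr\gamma_L^2=o(L^2)$. This proves
part 1.

\emph{Imaginary twist.} Let $\lambda'<\lambda''<\lambda(\mu)$ and $|g|\le\lambda'$. Let
$0<\varepsilon\le1/12$ and $r=\lfloor\varepsilon L\rfloor$. For $x\in\Lambda_L$ let $B_x$
be the arc $(x-r,x+r)$. If $u$ is an end point of $B_x$, then \eqref{eq:end} and the two
lemmas give
\[
\chi_{B_x}(x,u)\le e^{-\lambda''r+o(L)}\,,
\]
uniformly in $x$. For an arc containing the bond that closes the ring, first use
\eqref{eq:sub} to split it there into two intervals of $\Z$.

Let $G^g$ be the correlation function of $H_L(g)$ at inverse temperature $\beta$, and let
$\chi^g$ be its integral over $\tau$. On an arc the twist can be removed by conjugation,
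so it multiplies $G_{B_x}(x,y;\tau)$ by at most $e^{\lambda'r}$. Take $\beta$ large,
depending on $L$ and $V$ but not on $g$. Then the boundary terms in \eqref{eq:sl}, with
$\Lambda=B_x$, have total weight at most
$\vartheta=e^{-(\lambda''-\lambda')\varepsilon L+o(L)}$. The suprema of $G^g$ and $\chi^g$
are finite, so the boundary terms can be absorbed on the left side. Together with
\eqref{eq:supG} and Lemma~\ref{lem:wegner}, this gives
\[
\sup G^g+\sup\chi^g\le e^{\lambda'\varepsilon L+o(L)}\,.
\]
If $x$ and $y$ are at distance at least $L/3$ on the ring, we can iterate \eqref{eq:sl} at
least $1/(4\varepsilon)$ times before the first term contributes. For such pairs,
\begin{equation}\label{eq:far}
\chi^g(x,y)\,\sup G^g\le
\exp\Big(-\tfrac14(\lambda''-\lambda')L+2\lambda'\varepsilon L+o(L)\Big)\le e^{-2cL}
\end{equation}
with some $c>0$, provided $\varepsilon$ is small and $L$ is large.

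Let $F(g)=\beta^{-1}\log\tr e^{-\beta(H_L(g)-\mu N)}$. If every bond is given its own
twist, then $F$ depends only on the sum of the twists. We may therefore compute $F''$ by
differentiating once at each of two opposite bonds $b$ and $b'$:
\[
F''(g)=L^2\int_0^\beta\big[\langle I_b(0)I_{b'}(\tau)\rangle
-\langle I_b\rangle\langle I_{b'}\rangle\big]\,d\tau\,,\qquad
I_{\{x,x+1\}}=e^ga^\dagger_{x+1}a_x-e^{-g}a_x^\dagger a_{x+1}\,.
\]
By \eqref{eq:kuo} with $X=\emptyset$, each of the four resulting terms is bounded by a
constant times a product of two functions $G^g$ between the two bonds. So \eqref{eq:far}
gives $F''\le e^{-cL}$ on $[-\lambda',\lambda']$. Letting $\beta\to\infty$, we conclude
that
\begin{equation}\label{eq:concave}
g\mapsto-\cE_L(\mu,g)-\tfrac12g^2e^{-cL}\quad\text{is concave and even on }
[-\lambda',\lambda']\,.
\end{equation}
Thus $0\le\cE_L(\mu,0)-\cE_L(\mu,g)\le g^2e^{-cL}$, almost surely for large $L$. Part 3
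follows by dominated convergence.

\emph{Real twist.} The minimizer $N_\mu$ is unique, so \eqref{eq:concave} implies
$-\partial_g^2E_L(N_\mu,0)\le e^{-cL}$. Let $\psi>0$ be the ground state in the occupation
number basis, and let $\phi$ be a real function of the configuration $\mathbf n$. The
expectation of $H_L(is)-E_L(N_\mu,0)$ in the state $e^{is\phi}\psi$ is
\[
\sum_{\mathbf n\ne\mathbf n'}|\langle\mathbf n'|H_L(0)|\mathbf n\rangle|\,
\psi(\mathbf n)\psi(\mathbf n')\,
\big[1-\cos s\big(d+\phi(\mathbf n)-\phi(\mathbf n')\big)\big]\,,
\]
where $d=\pm1$ is the direction of the hop from $\mathbf n$ to $\mathbf n'$. For every $s$
this is at most its quadratic Taylor term. The first-order correction to the ground state
is purely imaginary, so we can choose $\phi$ such that $e^{is\phi}\psi$ is exact to first
order. The quadratic term then equals $-\frac12s^2\partial_g^2E_L(N_\mu,0)$. Taking
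$s=\theta/L$ gives the upper bound in part 2. The lower bound is the diamagnetic
inequality.
\end{proof}

\appendix
\section{Appendix: The hard-core limit}\label{app}

\begin{proof}[Proof of Corollary~\ref{cor:largeU}]
Fix $0<h<1$. Put $s(\nu)=\sqrt{\pi^2+\nu^2}$ and $g(\nu)=\log(s(\nu)/h)$. This choice is
allowed in \eqref{eq:pre}, because we showed that the bound holds with the supremum over
$g$ under the integral. By \eqref{eq:herm} we may replace $p(\,\cdot\,,g)$ by $p^g$ there.

As $U\to\infty$, finite-volume ground state energies converge to their hard-core values.
The finite-volume errors in the pressure are uniform in $U\ge1$, by \eqref{eq:nbar} and
its analogue for hopping $\cosh g$. Hence $p$ and $p^g$ converge pointwise, with uniform
quadratic bounds, and $d\rho$ converges vaguely, with uniform linear growth. It follows
that our lower bound on $\lambda$ converges in $L^1(I)$ to its value at $U=\infty$. It
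suffices to show that this value is at least $\lambda_0(\mu)-Ch$ on $I$, with $C$
independent of $h$.

For $U=\infty$ the open chain is a free Fermi gas, and $2h\cosh g=s+O(h^2)$. Therefore
\[
hp^{g}(\mu+\nu/h)\le\int_{-\pi}^\pi(\nu+s\cos t)_+\frac{dt}{2\pi}+Ch
=\frac\nu2+\frac\nu\pi\arctan\frac\nu\pi+1+Ch\,.
\]
Moreover $p(\mu)\ge0$, and $d\rho$ is a probability measure of compact support. Since
$\log(1-e^{-x})\ge\log x-x$, the last term of \eqref{eq:pre} is at least
$\log h+\lambda_0(\mu)-Ch$. The two terms $\log h$ cancel, and the lower bound is at least
\[
\lambda_0(\mu)-Ch+\int\Big[\log s(\nu)-\frac\nu\pi\arctan\frac\nu\pi-1\Big]k(\nu)\,d\nu\,.
\]
With $z=\frac12+\frac{i\nu}{2\pi}$, the square bracket equals
$2\operatorname{Re}(z\log z)+\log2\pi-1$. Jensen's representation of the Riemann zeta
function \cite{Je} reads $(w-1)\zeta(w)=\int z^{1-w}k(\nu)\,d\nu$. Differentiating at
$w=0$ gives
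\[
\int z\log z\;k(\nu)\,d\nu=\zeta'(0)-\zeta(0)=\tfrac12(1-\log2\pi)\,.
\]
So the remaining integral vanishes, and the proof is complete.
\end{proof}

\end{document}
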